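\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\girth}{girth}

\begin{document}

\title[An order-theoretic obstruction to the QWEP]{An order-theoretic obstruction to the QWEP\\ for $B(H)\otimes B(H)$ and for reduced group C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
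We prove that $B(\ell_2)\otimes_{\min}B(\ell_2)$ is not a quotient of a C*-algebra with the weak expectation property, and that the same holds for the reduced C*-algebra of some finitely generated residually finite group. Both algebras admit a completely positive retraction onto the full C*-algebra of a free group. As a result, one and the same instance of Wittstock's matricial Riesz separation problem is unsolvable in both.
\end{abstract}

\maketitle

\section{Introduction}

A unital C*-algebra $A\subset B(H)$ has Lance's \emph{weak expectation property} (WEP) if the canonical map $A\to A^{**}$ extends to a unital completely positive map on $B(H)$ \cite{Lance}. A C*-algebra is \emph{QWEP} if it is a quotient of a C*-algebra with the WEP. Kirchberg \cite{Ki93} showed that three statements are equivalent: every C*-algebra is QWEP; the full C*-algebra of a non-abelian free group has the WEP; the Connes embedding problem has a positive answer. They are now known to be false, by the work of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. One would therefore like to know which of the standard constructions can destroy the QWEP.

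Many of them cannot. The QWEP passes to products, increasing unions, biduals, crossed products by amenable groups, spatial tensor products of von Neumann algebras, and minimal tensor products with nuclear algebras; see \cite[Section 4]{OzQWEP} and \cite{PiBook}. These results leave two basic questions undecided, and to our knowledge both have remained open. The first is whether $B(\ell_2)\otimes_{\min}B(\ell_2)$ is QWEP. The second is whether the reduced C*-algebra $C^*_r(G)$ is QWEP whenever the von Neumann algebra $L(G)$ is, for instance when $G$ is residually finite. In each case the weak closure in the defining representation is QWEP, so the issue lies in the other representations.

The closest earlier result on the first question is Ozawa's theorem that $B(\ell_2)\otimes_{\min}B(\ell_2)$ does not have the WEP \cite{OzExp}. It followed the theorem of Junge and Pisier that the minimal and maximal norms differ on this tensor product \cite{JP}. For the local lifting property, which is dual to the WEP, failure of permanence under maximal tensor products was recently shown by Ioana \cite{Ioana} and Roydor \cite{Roydor}. None of these results excludes the QWEP.

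The main result of this paper is that $B(\ell_2)\otimes_{\min}B(\ell_2)$ is not QWEP. Let $\F$ be the free group on two generators. We show that if $A$ and $B$ are any two C*-algebras containing $C^*(\F)$, then the diagonal copy of $C^*(\F)$ in $A\otimes_{\min}B$ is the range of a conditional expectation (Theorem \ref{thm:main}). For the failure of the QWEP it is even enough that $A$ and $B$ contain good copies of one three-dimensional operator space (Theorem \ref{thm:local}). This determines exactly when the minimal tensor product of two von Neumann algebras is QWEP (Corollary \ref{cor:vN}).

Our second result answers the other question, also negatively. We construct a finitely generated residually finite group $G$ such that the identity map of $C^*(\F)$ factors through $C^*_r(G)$ by unital completely positive maps (Theorem \ref{thm:group}). Then $L(G)$ is QWEP and $C^*_r(G)$ is not. The closest earlier work here is Osajda's construction of residually finite non-exact groups \cite{OsRF}, whose scheme we follow. The two retractions are constructed without using \cite{MIP}, which enters only in the passage to the QWEP.

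For that passage we use Lupini's characterization of the WEP in terms of Wittstock's matricial Riesz separation property \cite{Lupini}. According to it, a failure of the WEP is always witnessed by a single finite matrix inequality $\sigma\otimes v\le x$ in an unknown $v$. We take such an inequality with coefficients in $C^*(\F)$ and observe that each of its images in a QWEP algebra is approximately solvable. The retractions carry a hypothetical solution back to $C^*(\F)$. To construct them we let $\F$ act on suitable finite quotients and average matrices along their diagonals. The averaging preserves the order on matrices with summable rows and columns, and both of our algebras are mapped into the closure of this class. The proof of positivity combines the wall metrics of Arzhantseva, Guentner and \v{S}pakula \cite{AGS}, Haagerup's kernels $r^{|g|}$ \cite{Haagerup}, and the density theorem of Lubotzky and Shalom \cite{LS}. Twisting operators on finite quotients by finite representations is a familiar device in the study of Roe algebras; see \cite{WY}.

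There are two further sections. Section \ref{sec:tensor} sets up the order-theoretic obstruction, constructs the averaging map, and treats tensor products. Section \ref{sec:group} constructs the group $G$.

C*-algebras are unital unless we say otherwise, $\otimes$ is the minimal tensor product, and ucp means unital completely positive. A linear map and its matrix amplifications are denoted by the same letter. We call $D$ a \emph{retract} of $A$ if there are ucp maps $D\to A\to D$ whose composition is the identity. The free generators of $\F$ are $g_1,g_2$, and $|g|$ is the word length. The canonical unitaries of $C^*(\F)$ are $u_g$, and $u_i=u_{g_i}$.

\section{The QWEP and minimal tensor products}\label{sec:tensor}

\subsection{Matricial Riesz separation}

Set $\sigma_n=1_n\oplus(-1_n)\in M_{2n}(\C)$. The notions of $\sigma$-positivity and lower bound below are due to Wittstock \cite{Wi81}.

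\begin{definition}
A \emph{Riesz datum} over a C*-algebra $A$ is a selfadjoint element $x$ of $M_{2n}(\C)\otimes M_q(A)$, for some $n,q\geq1$. It is \emph{$\sigma$-positive} if $\sum_j\gamma_j^*x\gamma_j\ge0$ for every finite family $\gamma_j\in M_{2n,m}(\C)$ with $\sum_j\gamma_j^*\sigma_n\gamma_j=0$. A \emph{lower bound} for $x$ is a selfadjoint $v$ with $\sigma_n\otimes v\le x$. The \emph{defect} of $x$ is
\[
\df_A(x)=\inf\{\varepsilon\ge0:\ \sigma_n\otimes v\le x+\varepsilon1\text{ for some }v\in M_q(A)_{\sa}\}.
\]
\end{definition}

Three facts are immediate from the definition. A ucp map preserves $\sigma$-positivity and does not increase the defect. The defect is a $1$-Lipschitz function of $x$. If $A\subset B(H)$ and $x$ has a lower bound in $M_q(B(H))$, then $x$ is $\sigma$-positive. Wittstock proved the converse of the last fact: every $\sigma$-positive datum has a lower bound in $M_q(B(H))$ \cite[Satz 3.6]{Wi81}, \cite[Theorem 2.4]{Wi84}.

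We need Lupini's theorem \cite{Lupini} only in its approximate form, for which we include a direct proof.

\begin{proposition}[Lupini]\label{prop:Lupini}
A C*-algebra $A\subset B(H)$ has the WEP if and only if $\df_A(x)=0$ for every $\sigma$-positive Riesz datum $x$ over $A$.
\end{proposition}

\begin{proof}
Assume that $A$ has the WEP and that $x$ is $\sigma$-positive. Applying a weak expectation to a lower bound in $M_q(B(H))$ gives a lower bound in $M_q(A^{**})$. Suppose that $\df_A(x)>0$. Then $x$ lies outside the closure of the convex cone
\[
\{\sigma_n\otimes v+p:\ v\in M_q(A)_{\sa},\ p\ge0\}.
\]
By the Hahn--Banach theorem there is a positive functional $f$ that vanishes on $\sigma_n\otimes M_q(A)$ and has $f(x)<0$. Its normal extension vanishes on $\sigma_n\otimes M_q(A^{**})$. This contradicts the existence of a lower bound in $M_q(A^{**})$.

Assume now that all these defects vanish. Let $E\subset B(H)$ be a finite-dimensional operator system, $p\in M_m(E)^+$, and $\varepsilon>0$. We claim that there is a selfadjoint linear map $\theta:E\to A$ that fixes $E\cap A$ and satisfies $\theta(p)\ge-\varepsilon1$.

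We may assume $E\not\subset A$. Choose a basis $y_1,\dots,y_q$ of $E_{\sa}$ modulo $(E\cap A)_{\sa}$, and write
\[
p=z-\sum_j\beta_j\otimes y_j,\qquad z\in M_m(E\cap A)_{\sa},\quad\beta_j\in M_m(\C)_{\sa}.
\]
Let $c_j\in M_{2m,m}(\C)$ be the column with blocks $(1+\beta_j^+)^{1/2}$ and $(1+\beta_j^-)^{1/2}$. It is injective, and $c_j^*\sigma_mc_j=\beta_j$. Put $n=qm$ and identify $\sigma_n$ with $1_q\otimes\sigma_m$. Define an injective map $c:\C^m\to\C^{2n}\otimes\C^q$ by $c\xi=\sum_j(e_j\otimes c_j\xi)\otimes e_j$. Then
\begin{equation}\label{eq:compress}
c^*(\sigma_n\otimes v)c=\sum_j\beta_j\otimes v_{jj}\qquad(v\in M_q(B(H))).
\end{equation}
Let $d=(c^*c)^{-1}c^*$, so that $P=cd$ is the projection onto the range of $c$. Set $Y=\sigma_n\otimes\operatorname{diag}(y_1,\dots,y_q)$. By \eqref{eq:compress} we have $c^*Yc\le z$, whence $PYP\le d^*zd$. For $\eta>0$ and $L=\|Y\|+\|Y\|^2/\eta$ we get
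\[
Y\le PYP+\eta P+L(1-P)\le x:=d^*zd+\eta P+L(1-P).
\]
Thus $x$ is a $\sigma$-positive datum over $A$, and there is $v\in M_q(A)_{\sa}$ with $\sigma_n\otimes v\le x+\eta1$. Compressing by $c$ gives $\sum_j\beta_j\otimes v_{jj}\le z+2\eta c^*c$. For small $\eta$, the assignment $\theta(y_j)=v_{jj}$ proves the claim.

Apply the claim to direct sums $p$ of larger and larger finite sets of positive matrices over $B(H)$, with $\varepsilon\to0$. Once the set contains $\|b\|1\pm b$ for a selfadjoint $b$, we have $\|\theta(b)\|\le\|b\|+\varepsilon$. Hence the maps $\theta$ have a pointwise weak* limit along a cofinal ultrafilter. The limit is a ucp map $B(H)\to A^{**}$ that fixes $A$.
\end{proof}

\subsection{An obstruction to the QWEP}

A datum over a quotient need not lift to a $\sigma$-positive one. It does lift if it comes from a $\sigma$-positive datum over $C^*(\F)$.

\begin{lemma}\label{lem:QWEP}
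Let $A$ be QWEP, let $\iota:C^*(\F)\to A$ be ucp, and let $x$ be a $\sigma$-positive Riesz datum over $C^*(\F)$. Then $\df_A(\iota(x))=0$.
\end{lemma}

\begin{proof}
Write $A=B/J$, where $B$ is unital and has the WEP. By Kirchberg's lifting theorem \cite[Theorem 13.1.3]{BO}, $\iota$ lifts to a ucp map $\tilde\iota:C^*(\F)\to B$. The datum $\tilde\iota(x)$ is $\sigma$-positive, so its defect is zero by Proposition \ref{prop:Lupini}. The quotient map does not increase the defect.
\end{proof}

The next lemma is standard.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item For any contractions $b_1,b_2\in A$ there is a ucp map $\iota:C^*(\F)\to A$ with $\iota(u_i)=b_i$.
\item If $T:C^*(\F)\to C^*(\F)$ is ucp and $\|T(u_i)-u_i\|\le\delta$ for $i=1,2$, then $\|T(u_g)-u_g\|\le|g|\sqrt{2\delta}$ for all $g\in\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), dilate $b_1,b_2$ to unitaries in $M_2(A)$ and take a corner of the resulting homomorphism. For (2), represent $C^*(\F)$ faithfully and write $T=V^*\pi(\cdot)V$ in Stinespring form. The function $g\mapsto\|\pi(u_g)V-Vu_g\|$ is symmetric and subadditive, and it dominates $\|T(u_g)-u_g\|$. Its square at $g_i$ is $\|2-T(u_i)^*u_i-u_i^*T(u_i)\|\le2\delta$.
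\end{proof}

\begin{proposition}\label{prop:obstruction}
There are a $\sigma$-positive Riesz datum $x$ over $C^*(\F)$ and a constant $\delta>0$ with the following property. Let $b_1,b_2$ be contractions in a C*-algebra $A$, and suppose that some ucp map $\Phi:A\to C^*(\F)$ satisfies $\|\Phi(b_i)-u_i\|\le\delta$ for $i=1,2$. Then $\df_A(\iota(x))>0$ for every ucp map $\iota:C^*(\F)\to A$ with $\iota(u_i)=b_i$. In particular, $A$ is not QWEP.
\end{proposition}

\begin{proof}
By \cite{MIP} and \cite{Ki93}, $C^*(\F)$ does not have the WEP. Proposition \ref{prop:Lupini} gives a $\sigma$-positive datum $x_0$ over it with defect $d>0$. Choose a selfadjoint $x_1$ with entries in the group ring such that $\|x_1-x_0\|\le d/4$, and put $x=x_1+(d/4)1$. Then $x\ge x_0$, so $x$ is $\sigma$-positive, and its defect is at least $d/2$.

Only finitely many $u_g$ occur in $x$. By Lemma \ref{lem:standard}(2) we can choose $\delta>0$ such that $\|T(x)-x\|\le d/4$ for every ucp map $T:C^*(\F)\to C^*(\F)$ with $\|T(u_i)-u_i\|\le\delta$. Taking $T=\Phi\circ\iota$ we obtain
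\[
\df_A(\iota(x))\ge\df_{C^*(\F)}(T(x))\ge d/4 .
\]
The last assertion follows from Lemma \ref{lem:standard}(1) and Lemma \ref{lem:QWEP}.
\end{proof}

\subsection{Walls and regular operators}

Let $K$ be a normal subgroup of finite index in $\F$. The Cayley graph of $\F/K$ has an edge from $y$ to $yg_i$ for each vertex $y$ and each $i$. Denote its edge set by $\mathcal E$. For $w\in\F$, let $o(w)\subset\mathcal E$ be the set of edges traversed an odd number of times by the path that starts at the identity and reads $w$. Then
\begin{equation}\label{eq:cocycle}
o(ww')=o(w)\mathbin{\triangle}w\cdot o(w'),
\end{equation}
so $w\mapsto(o(w),wK)$ is a homomorphism into the finite group $\Z_2^{\mathcal E}\rtimes(\F/K)$. Denote its kernel by $K^\sharp$, and note that $K^\sharp\subset K$. On $X=\F/K^\sharp$ we have the well-defined function $\ell(wK^\sharp)=|o(w)|$. This is the wall metric on the $\Z_2$-homology cover studied in \cite{AGS}. We prove the two properties of it that we need.

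\begin{lemma}\label{lem:walls}
\begin{enumerate}
\item For $0<r<1$, the function $r^{\ell}$ is positive definite on $X$.
\item Suppose that $K$ contains no nontrivial element of length at most $R$. Then $w\mapsto wK^\sharp$ is a bijection from $\{w\in\F:|w|\le R\}$ onto $\{h\in X:\ell(h)\le R\}$, and on this ball $\ell(wK^\sharp)=|w|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:cocycle}, $\ell(x^{-1}y)=|o(x)\mathbin{\triangle}o(y)|$. Hence the kernel $r^{\ell(x^{-1}y)}$ is a product, over the edges, of pullbacks of the positive matrix $\left(\begin{smallmatrix}1&r\\ r&1\end{smallmatrix}\right)$.

(2) If $|w|\le R$, the path reading the reduced word $w$ is simple. So $\ell(wK^\sharp)=|w|$, and $w$ can be recovered from $o(w)$. Conversely, let $w\in\F$ satisfy $|o(w)|\le R$. Then $o(w)$ contains no cycle, and its set of vertices of odd degree is $\{K\}\mathbin{\triangle}\{wK\}$. Such a forest is empty or is a simple path from $K$ to $wK$. The word $w'$ read along this path has $|w'|\le R$, $o(w')=o(w)$ and $w'K=wK$. Thus $w'K^\sharp=wK^\sharp$.
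\end{proof}

Call a sequence $(K_k)$ of finite-index normal subgroups of $\F$ \emph{cofinal} if every finite-index subgroup contains $K_k$ for all large $k$. Such sequences exist. Since $\F$ is residually finite, the hypothesis of Lemma \ref{lem:walls}(2) holds for each fixed $R$ when $k$ is large.

Fix a cofinal sequence. Let $X_k=\F/K_k^\sharp$, with quotient map $q_k$ and length function $\ell_k$, and put
\[
\mathcal B=\prod_kB(\ell_2(X_k)).
\]
We regard operators on $\ell_2(X_k)$ as matrices indexed by $X_k$. Let $\rho=(\rho_k):C^*(\F)\to\mathcal B$ be the homomorphism for which $\rho_k(u_g)(x,y)$ is $1$ if $y=xq_k(g)$ and $0$ otherwise. We say that $T=(T_k)\in\mathcal B$ is \emph{regular} if
\[
\|T\|_{\reg}:=\sup_k\max_{x\in X_k}\max\Big\{\sum_y|T_k(x,y)|,\ \sum_y|T_k(y,x)|\Big\}<\infty .
\]
The regular elements form a unital $*$-subalgebra of $\mathcal B$. Let $\mathcal D$ be its closure in the operator norm. Note that $\rho(C^*(\F))\subset\mathcal D$.

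\begin{proposition}\label{prop:average}
There is a ucp map $\Psi:\mathcal D\to C^*(\F)$ such that $\Psi\circ\rho$ is the identity.
\end{proposition}

\begin{proof}
For a regular $T$ and $h\in X_k$, put
\[
\widehat T_k(h)=\frac1{|X_k|}\sum_{x\in X_k}T_k(x,xh),\qquad\text{so that}\qquad\sum_{h\in X_k}|\widehat T_k(h)|\le\|T\|_{\reg}.
\]
Fix a free ultrafilter $\omega$ on $\mathbb N$, and set $\widehat T(g)=\lim_{k\to\omega}\widehat T_k(q_k(g))$ for $g\in\F$. The maps $q_k$ are eventually injective on every ball, so $\sum_g|\widehat T(g)|\le\|T\|_{\reg}$. We can therefore define
\[
\Psi(T)=\sum_{g\in\F}\widehat T(g)u_g\in C^*(\F).
\]
This map is linear, and $\Psi(\rho(u_g))=u_g$. It remains to show that it is completely contractive for the operator norm, since it then extends to a ucp map on $\mathcal D$.

Let $\pi$ be a finite-dimensional unitary representation of $\F$ with finite image, and let $0<r<1$. For large $k$, $\pi$ factors through $X_k$. By Lemma \ref{lem:walls}(1) there are a unitary representation $\pi'$ of $X_k$ and an isometry $W$ with $W^*\pi'(h)W=r^{\ell_k(h)}\pi(h)$. Indeed, one can tensor $\pi$ with the GNS representation of $r^{\ell_k}$. Define an isometry $V$ by
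\[
V\xi=|X_k|^{-1/2}\sum_{x\in X_k}\delta_x\otimes\pi'(x)W\xi .
\]
The map $\Psi_{k,r}(T)=V^*(T_k\otimes1)V$ is ucp on $\mathcal B$, and
\[
\Psi_{k,r}(T)=\frac1{|X_k|}\sum_{x,y}T_k(x,y)\,W^*\pi'(x^{-1}y)W=\sum_{h\in X_k}\widehat T_k(h)\,r^{\ell_k(h)}\pi(h).
\]
Let $T$ be regular and fix $R$. For large $k$, Lemma \ref{lem:walls}(2) gives
\[
\Big\|\Psi_{k,r}(T)-\sum_{|g|\le R}\widehat T_k(q_k(g))\,r^{|g|}\pi(g)\Big\|\le r^R\|T\|_{\reg}.
\]
Let first $k\to\omega$, then $R\to\infty$, and finally $r\to1$. Using the summability of $\widehat T$ we obtain
\[
\lim_{r\to1}\lim_{k\to\omega}\Psi_{k,r}(T)=\sum_g\widehat T(g)\pi(g)=\pi(\Psi(T)).
\]
Hence $\pi\circ\Psi$ is completely contractive. By the theorem of Lubotzky and Shalom \cite[Theorem 2.2]{LS}, the direct sum of all such $\pi$ is faithful on $C^*(\F)$. So $\Psi$ is completely contractive.
\end{proof}

\subsection{The proof of the main theorem}

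Tensor products lead to regular operators through the entrywise product of matrices.

\begin{lemma}\label{lem:Schur}
There is a ucp map $\Phi_0:\mathcal B\otimes\mathcal B\to C^*(\F)$ with $\Phi_0(\rho(u_g)\otimes\rho(u_g))=u_g$ for all $g\in\F$.
\end{lemma}

\begin{proof}
For each $k$, consider the representation $a\otimes b\mapsto a_k\otimes b_k$ of $\mathcal B\otimes\mathcal B$ and compress it by the isometry $\delta_x\mapsto\delta_x\otimes\delta_x$. Together these compressions give a ucp map $\mu:\mathcal B\otimes\mathcal B\to\mathcal B$ with
\[
\mu(a\otimes b)_k(x,y)=a_k(x,y)\,b_k(x,y).
\]
By the Cauchy--Schwarz inequality, $\|\mu(a\otimes b)\|_{\reg}\le\|a\|\|b\|$. Hence $\mu$ takes values in $\mathcal D$. Moreover $\mu(\rho(u_g)\otimes\rho(u_g))=\rho(u_g)$, because the entries of $\rho(u_g)$ are $0$ or $1$. Take $\Phi_0=\Psi\circ\mu$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be C*-algebras that contain $C^*(\F)$ as a unital subalgebra. Then:
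\begin{enumerate}
\item the homomorphism $\Delta:C^*(\F)\to A\otimes B$, $u_g\mapsto u_g\otimes u_g$, is injective, and there is a conditional expectation onto its range;
\item $A\otimes B$ is not QWEP.
\end{enumerate}
In particular, $B(\ell_2)\otimes_{\min}B(\ell_2)$ is not QWEP.
\end{theorem}

\begin{proof}
Since $\mathcal B$ is injective, $\rho$ extends to ucp maps $\phi_A:A\to\mathcal B$ and $\phi_B:B\to\mathcal B$. The ucp map $\Phi=\Phi_0\circ(\phi_A\otimes\phi_B)$ is a left inverse of $\Delta$. Thus $\Delta$ is injective, and $\Delta\circ\Phi$ is the required expectation. Assertion (2) follows from Proposition \ref{prop:obstruction} with $b_i=u_i\otimes u_i$.
\end{proof}

Every C*-completion of the algebraic tensor square of $B(\ell_2)$ has the minimal one as a quotient, so none of them is QWEP.

\begin{remark}
The analog of (1) for $C^*_r(\F)\otimes_{\max}C^*_r(\F)$ is classical; see \cite{PiBook}. It can be applied to the minimal tensor product of specially built algebras on which the two norms agree, such as those of Kirchberg \cite{Ki93} and Pisier \cite{PiWEP}. For this reason we do not claim as new the bare fact that some minimal tensor product of QWEP algebras is not QWEP. That route is not available for $B(\ell_2)$, by \cite{JP}.
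\end{remark}

The obstruction is a finite inequality with positive defect, so it survives perturbation. This allows us to replace the hypothesis of Theorem \ref{thm:main} by a three-dimensional one. Let $\ell_1^3$ be the operator space spanned by $u_0:=1$, $u_1$ and $u_2$ in $C^*(\F)$, and let $d_{\mathrm{cb}}$ be the completely bounded Banach--Mazur distance.

\begin{theorem}\label{thm:local}
There is $\eta>0$ with the following property. If each of the C*-algebras $A$ and $B$ has a subspace $E$ with $d_{\mathrm{cb}}(E,\ell_1^3)<1+\eta$, then $A\otimes B$ is not QWEP.
\end{theorem}

\begin{proof}
Let $\delta$ be as in Proposition \ref{prop:obstruction}, and choose $0<\eta<1$ with $2(\eta+\sqrt{2\eta})\le\delta$. There is a linear isomorphism $\theta:\ell_1^3\to E\subset A$ such that $\theta$ and $(1-\eta)\theta^{-1}$ are completely contractive. Put $a_i=\theta(u_i)$ for $i=0,1,2$.

Fix $k$, and apply the extension and factorization theorems for completely bounded maps \cite[Chapter 8]{Paulsen} to $(1-\eta)\rho_k\circ\theta^{-1}$. We obtain a unital representation $\pi$ of $A$ and isometries $V,W$ with $V^*\pi(a_i)W=(1-\eta)\rho_k(u_i)$. The case $i=0$ gives $\|\pi(a_0)W-V\|^2\le2\eta$. Hence the ucp map $\phi_k=W^*\pi(\cdot)W$ satisfies
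\[
\|\phi_k(a_0^*a_i)-\rho_k(u_i)\|\le\eta+\sqrt{2\eta}\qquad(i=1,2).
\]
Let $\phi_A=(\phi_k):A\to\mathcal B$. Construct contractions $a_i'\in B$ and $\phi_B:B\to\mathcal B$ in the same way. Then Proposition \ref{prop:obstruction} applies to $b_i=a_0^*a_i\otimes a_0'^*a_i'$ and $\Phi=\Phi_0\circ(\phi_A\otimes\phi_B)$.
\end{proof}

\begin{corollary}\label{cor:vN}
For nonzero von Neumann algebras $M$ and $N$, the following are equivalent:
\begin{enumerate}
\item $M\otimes_{\min}N$ is QWEP;
\item $M$ and $N$ are QWEP, and at least one of them is nuclear as a C*-algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
The QWEP is preserved by tensoring with a nuclear algebra, and it passes to subalgebras that are ranges of conditional expectations \cite[Proposition 4.1]{OzQWEP}. It therefore suffices to show that (1) fails when neither algebra is nuclear. A non-nuclear von Neumann algebra contains $\prod_nM_n(\C)$ as a possibly non-unital subalgebra \cite{Wassermann}. Since $C^*(\F)$ is separable and residually finite-dimensional, this product contains $\ell_1^3$ completely isometrically. Now apply Theorem \ref{thm:local}.
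\end{proof}

For example, $\mathcal R\otimes_{\min}\mathcal R$ is not QWEP, where $\mathcal R$ is the hyperfinite $\mathrm{II}_1$ factor.

\section{The QWEP and reduced group C*-algebras}\label{sec:group}

To apply Proposition \ref{prop:average} to a reduced group C*-algebra, we embed the Cayley graphs of the groups $X_k$ into a residually finite group. We follow the scheme of \cite{OsRF}: pass to finite covers of small cancellation graphs, one at a time, so that previously chosen finite quotients survive. We need to control which covers occur, so we give the argument in full.

\subsection{Graphical small cancellation}

A \emph{labelling} of a graph $\Omega$ by a finite set $S$ assigns an element of $S\cup S^{-1}$ to each oriented edge, opposite orientations receiving inverse labels. It is \emph{reduced} if non-backtracking paths have freely reduced labels. The group $\Gamma(\Omega)$ is the quotient of the free group $F_S$ by the normal closure of the labels of closed paths.

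A \emph{piece} is a non-backtracking path whose label is also read on a second path, which is not the image of the first under a label-preserving automorphism of $\Omega$. A reduced labelling satisfies $Gr'(\lambda)$ if every piece contained in a simple closed path $C$ has length less than $\lambda|C|$. We fix $\lambda=1/12$ and use the following four results.

\begin{enumerate}
\item[(S1)] Let $(\Theta_k)$ be finite connected graphs of uniformly bounded degree, with girth tending to infinity and with bounded ratio of diameter to girth. After passing to a subsequence, $\bigsqcup_k\Theta_k$ has a reduced labelling by a finite set with the following property. The label of a non-backtracking path in $\Theta_k$ of length at least $\lambda\girth(\Theta_k)$ is read on no other path of $\bigsqcup_j\Theta_j$. This is Osajda's labelling theorem \cite[Theorem 1]{OsLab}.
\item[(S2)] If $\Omega$ satisfies $Gr'(\lambda)$, then every label-preserving map from a component of $\Omega$ to the Cayley graph of $\Gamma(\Omega)$ is an isometric embedding \cite[Lemma 2.15]{GS}.
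\item[(S3)] If $\Omega$ satisfies $Gr'(\lambda)$, then every nonempty freely reduced word that is trivial in $\Gamma(\Omega)$ has a subword $u$ that is read along a simple closed path $C$ of $\Omega$ and has $|u|>(1-3\lambda)|C|$. This is Greendlinger's lemma \cite[Section V.4]{LyS}, applied to the diagrams provided by \cite[Lemma 2.13]{Gruber}.
\item[(S4)] Let $\Lambda$ be hyperbolic and virtually compact special, and let $H\le\Lambda$ be quasiconvex and malnormal. Then $H$ has a finite-index subgroup $\dot H$ such that $\Lambda/\langle\!\langle N\rangle\!\rangle$ is hyperbolic and virtually compact special for every finite-index normal subgroup $N$ of $H$ contained in $\dot H$. This is Wise's malnormal special quotient theorem \cite{Wise,AGM}. Virtually compact special groups are residually finite \cite{HW}.
\end{enumerate}

Consider the Cayley graphs of $SL_2(\Z/p\Z)$, for large primes $p$, with respect to $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Their girth and diameter are both of order $\log p$ \cite{Margulis,Lubotzky}. So (S1) gives finite-index normal subgroups $M_k$ of $\F$ whose Cayley graphs $\Theta_k$ of $\F/M_k$ carry a labelling as in (S1), by a finite set $S$. We fix these data. We identify $M_k$ with the fundamental group of $\Theta_k$ at the identity vertex, so that reading labels defines a homomorphism $M_k\to F_S$. Covers of $\Theta_k$ are given the induced labelling.

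\begin{lemma}\label{lem:covers}
Let $J\subset\mathbb N$, and for $j\in J$ let $Y_j$ be a finite connected normal cover of $\Theta_j$. Then $\bigsqcup_{j\in J}Y_j$ satisfies $Gr'(\lambda)$.
\end{lemma}

\begin{proof}
Let $p$ be a subpath of a simple closed path $C$ in $Y_j$, with $|p|\ge\lambda|C|$. Then $|p|\ge\lambda\girth(\Theta_j)$. By (S1), any path with the same label has the same projection to $\Theta_j$ as $p$. It is therefore the image of $p$ under a deck transformation, and $p$ is not a piece.
\end{proof}

\begin{lemma}\label{lem:malnormal}
Fix $k$, let $Y_j$ be a finite connected normal cover of $\Theta_j$ for each $j<k$, and let $\Lambda=\Gamma(Y_1\sqcup\dots\sqcup Y_{k-1})$. Then the homomorphism $M_k\to\Lambda$ is injective, and its image $H$ is undistorted and malnormal.
\end{lemma}

\begin{proof}
A non-backtracking path in $\Theta_k$ lifts to a geodesic in any finite normal cover $Y$ of sufficiently large girth. By Lemma \ref{lem:covers} and (S2), its label is a geodesic word in $\Gamma(Y_1\sqcup\dots\sqcup Y_{k-1}\sqcup Y)$. This group is a quotient of $\Lambda$, so the label is also geodesic in $\Lambda$. Hence the universal cover of $\Theta_k$ embeds isometrically in the Cayley graph of $\Lambda$, as a tree $\mathcal T$ through the identity. It follows that $M_k\to\Lambda$ is injective. Its image $H$ acts on $\mathcal T$ freely with quotient $\Theta_k$, so $H$ is undistorted.

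Before proving malnormality we note a consequence of (S1). Let $C$ be a simple closed path in $Y_j$, with $j<k$. Then
\begin{equation}\label{eq:short}
\text{a reduced word read both along $C$ and in $\mathcal T$ has length less than }\lambda\girth(\Theta_j)\le\lambda|C|.
\end{equation}

Suppose that $1\ne h\in H\cap gHg^{-1}$. Then $h$ has infinite order and preserves both $\mathcal T$ and $g\mathcal T$. Let $\gamma$ be a shortest path from $\mathcal T$ to $g\mathcal T$, with endpoints $z\in\mathcal T$ and $z'\in g\mathcal T$. Let $p$ be the geodesic in $\mathcal T$ from $z$ to $h^nz$, and let $p'$ be the geodesic in $g\mathcal T$ from $z'$ to $h^nz'$. Choose $n$ so large that both are longer than $\girth(\Theta_j)$ for all $j\le k$. Bars will denote reversed paths.

Assume first that $\gamma$ has positive length. By the minimality of $\gamma$, the closed path $p\,(h^n\gamma)\,\bar p'\,\bar\gamma$ does not backtrack. Apply (S3) to its label to obtain $u$ and $C$. By \eqref{eq:short}, the parts of $u$ in $p$ and in $\bar p'$ are each shorter than $\lambda|C|$, and $u$ does not contain all of $\bar p'$. So $u$ overlaps at most one of the two copies of $\gamma$. That overlap has length at most $|C|/2$, because $\gamma$ is geodesic. Thus $|u|<(1/2+2\lambda)|C|<(1-3\lambda)|C|$, a contradiction.

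Therefore $z=z'$. If $p\ne p'$, then the label of $p\bar p'$ freely reduces to a nonempty word that is trivial in $\Lambda$ and is a product of two words read in $\mathcal T$. This contradicts (S3) and \eqref{eq:short}. So $p=p'$, and $p$ and $g^{-1}p$ are two paths in $\mathcal T$ with the same label. By (S1) they have the same projection to $\Theta_k$. Hence $g^{-1}z\in Hz$, which means that $g\in H$.
\end{proof}

\subsection{A residually finite group}

\begin{proposition}\label{prop:RF}
There are a cofinal sequence $(K_k)$ in $\F$, a residually finite group $\Gamma$ generated by the finite set $S$, and injective maps $f_k:X_k=\F/K_k^\sharp\to\Gamma$ with pairwise disjoint images, such that
\[
f_k(xq_k(g_i))\in f_k(x)\,(S\cup S^{-1})\qquad(x\in X_k,\ i=1,2).
\]
\end{proposition}

\begin{proof}
We choose $K_k\subset M_k$ inductively. The Cayley graph of $X_k$, also denoted by $X_k$, is then a finite normal cover of $\Theta_k$. We arrange that $\Gamma_k=\Gamma(X_1\sqcup\dots\sqcup X_k)$ is hyperbolic and virtually compact special, and we choose a finite quotient $Q_k$ of $\Gamma_k$ along the way. We start from $\Gamma_0=F_S$.

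At stage $k$, Lemma \ref{lem:malnormal} identifies $M_k$ with a malnormal subgroup of $\Gamma_{k-1}$ that is undistorted, hence quasiconvex. Let $\dot M_k\le M_k$ be given by (S4). Choose a finite-index normal subgroup $K_k$ of $\F$ that is contained in
\begin{enumerate}
\item[(a)] $\dot M_k$;
\item[(b)] the kernel of $M_k\to F_S\to Q_j$, for each $j<k$;
\item[(c)] every subgroup of $\F$ of index at most $k$.
\end{enumerate}
This is possible because these are finitely many subgroups of finite index in $\F$. We have $\Gamma_k=\Gamma_{k-1}/\langle\!\langle K_k^\sharp\rangle\!\rangle$ and $K_k^\sharp\subset K_k$. By (a), the group $\Gamma_k$ is hyperbolic and virtually compact special. In particular it is residually finite, so there is a finite quotient $\Gamma_k\to Q_k$ that is injective on the ball of radius $k$. This completes the stage.

The sequence $(K_k)$ is cofinal by (c). Let $\Gamma=\Gamma(\bigsqcup_kX_k)$. By (b), each map $F_S\to Q_k$ factors through $\Gamma$. A word of length at most $k$ that is nontrivial in $\Gamma$ is nontrivial in $\Gamma_k$, and hence in $Q_k$. So $\Gamma$ is residually finite.

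By Lemma \ref{lem:covers} and (S2), each $X_k$ has a label-preserving embedding $f_k$ into the Cayley graph of $\Gamma$. In particular $\Gamma$ is infinite. We can therefore make the images disjoint by successively translating them on the left.
\end{proof}

\subsection{The retraction}

\begin{theorem}\label{thm:group}
There is a finitely generated residually finite group $G$ such that:
\begin{enumerate}
\item $C^*(\F)$ is a retract of $C^*_r(G)$;
\item $C^*_r(G)$ is not QWEP, although $L(G)$ is QWEP.
\end{enumerate}
Moreover, $G$ can be chosen so that $C^*_r(G)$ is simple and has a unique tracial state.
\end{theorem}

\begin{proof}
Take $(K_k)$, $\Gamma$ and $f_k$ from Proposition \ref{prop:RF}, and form $\mathcal B$, $\mathcal D$, $\rho$ and $\Psi$ for this cofinal sequence. For $x\in X_k$ and $i=1,2$, choose $s_k(x,i)\in S\cup S^{-1}$ with $f_k(xq_k(g_i))=f_k(x)s_k(x,i)$. Consider the finitely many sets
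\[
Z_{i,s}=\{f_k(x):\ k\in\mathbb N,\ x\in X_k,\ s_k(x,i)=s\}\subset\Gamma .
\]
For a suitable $m$ there is a function $\theta$ from $\Gamma$ to the $m$-th roots of unity such that every $Z_{i,s}$ is a union of level sets of $\theta$. Let
\[
G=\Z_m\wr\Gamma=\Big(\bigoplus_\Gamma\Z_m\Big)\rtimes\Gamma .
\]
This group is finitely generated, and it is residually finite by Gruenberg's theorem \cite{Gruenberg}.

Define a unitary representation $\pi$ of $G$ on $\ell_2(\Gamma)$ as follows. An element $\gamma\in\Gamma$ acts by $(\pi(\gamma)\xi)(z)=\xi(z\gamma)$. The generator of the copy of $\Z_m$ at $\gamma$ acts by multiplication by $z\mapsto\theta(z\gamma)$. This representation is induced from a character of the abelian group $\bigoplus_\Gamma\Z_m$. It is therefore weakly contained in the regular representation, and it extends to $C^*_r(G)$.

The algebra $\pi(C^*_r(G))$ contains the operator of multiplication by $\theta$. So it contains the projections $1_{Z_{i,s}}$ and the operators
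\[
t_i=\sum_{s\in S\cup S^{-1}}1_{Z_{i,s}}\,\pi(s)\qquad(i=1,2).
\]
The matrix of $t_i$ has entry $1$ at the positions $(f_k(x),f_k(xq_k(g_i)))$ and $0$ elsewhere. It is a partial permutation matrix, so $t_i$ is a contraction. Lift it to a contraction $b_i\in C^*_r(G)$.

Let $\kappa:B(\ell_2(\Gamma))\to\mathcal B$ be the ucp map given by $\kappa(T)_k(x,y)=T(f_k(x),f_k(y))$. Then $\kappa(t_i)=\rho(u_i)$. For $g\in G$, the unitary $\pi(g)$ has exactly one nonzero entry in each row and in each column, so $\|\kappa(\pi(g))\|_{\reg}\le1$. Hence $\kappa\circ\pi$ maps $C^*_r(G)$ into $\mathcal D$. We obtain a ucp map
\[
\Phi=\Psi\circ\kappa\circ\pi:C^*_r(G)\to C^*(\F)\qquad\text{with}\qquad\Phi(b_i)=u_i .
\]
Let $\iota:C^*(\F)\to C^*_r(G)$ be a ucp map with $\iota(u_i)=b_i$. By Lemma \ref{lem:standard}(2) with $\delta=0$, the composition $\Phi\circ\iota$ is the identity. This proves (1).

Proposition \ref{prop:obstruction} shows that $C^*_r(G)$ is not QWEP. On the other hand, $G$ is residually finite, so $L(G)$ embeds trace-preservingly in a tracial ultraproduct of matrix algebras. Hence $L(G)$ is QWEP \cite{Ki93}. This proves (2).

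Finally, the free product $G*\Z$ is finitely generated and residually finite \cite{Gruenberg}. Its reduced C*-algebra is simple with a unique tracial state \cite{PS}, and it has a conditional expectation onto $C^*_r(G)$. Composing $\Phi$ with this expectation shows that (1) and (2) hold for $G*\Z$ as well.
\end{proof}

In order-theoretic terms, let $x$ be the datum of Proposition \ref{prop:obstruction}. For all small $\varepsilon>0$, the inequality $\sigma_n\otimes v\le\iota(x)+\varepsilon1$ has a solution over $L(G)$ and has none over $C^*_r(G)$.

\begin{remark}
Suppose that a residually finite group $\Gamma$ preserves a probability measure on a subshift, and that the von Neumann crossed product is not Connes embeddable. Then $C^*_r(\Z_m\wr\Gamma)$ has a quotient that is not QWEP, for a suitable $m$. This would be another route to (2). Our proof needs no such action, and it gives the stronger assertion (1). That assertion forces $G$ to be non-exact, so Theorem \ref{thm:group} does not decide whether $C^*_r(SL_3(\Z))$ is QWEP.
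\end{remark}

\end{document}
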